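\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem*{defn}{Definition}

\def\N{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title{Bootstrap percolation with a fixed threshold in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $r$-neighbour bootstrap percolation, each vertex of a graph is initially infected with probability $p$, and the infection spreads to every vertex with at least $r$ infected neighbours. We study the critical probability $p_c$ at which the whole grid $[n]^d$ is likely to become infected. Balogh, Bollob\'as and Morris found a sharp threshold for $r=2$ and $d\gg\log n$, and conjectured that
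$$p_c([2]^d,r)=\exp\Big(-\Theta\big(d^{1/2^{r-1}}\big)\Big)$$
for every fixed $r$. We prove this conjecture. More generally, for each fixed $r\ge2$ we determine $\log p_c([n]^d,r)$ up to a constant factor, uniformly over all $n\ge2$ and $d\ge r$. We also close the gap in their theorem on the two-neighbour process, by showing that
$$p_c([2]^d,2)=\frac{16\lambda}{d^2}\left(1+\frac{2\ln d+O(1)}{\sqrt d}\right)2^{-2\sqrt d},$$
where $\lambda\approx1.166$, and that the critical window has width of order $p_c/\sqrt d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a graph and let $r\in\N$. Call a set $U\subset V(G)$ \emph{$r$-closed} if every vertex outside $U$ has fewer than $r$ neighbours in $U$. The \emph{$r$-neighbour bootstrap process}, introduced by Chalupa, Leath and Reich~\cite{CLR}, starts from a set $A$ of infected vertices and repeatedly infects any vertex with at least $r$ infected neighbours. It ends at the smallest $r$-closed set $[A]$ containing $A$, and $A$ \emph{percolates} if $[A]=V(G)$. Write $\Pr_p$ for the measure under which the vertices belong to $A$ independently with probability $p$, and set
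$$p_\alpha(G,r):=\inf\big\{p:\Pr_p(A\text{ percolates})\ge\alpha\big\}.$$
The \emph{critical probability} is $p_c=p_{1/2}$. Throughout, $\log$ denotes the logarithm to base $2$.

The grid $[n]^d$ is well understood when $2\le r\le d$ are fixed and $n\to\infty$. The order of $p_c([n]^d,r)$ was found by Aizenman and Lebowitz~\cite{AL} for $r=2$, by Cerf and Cirillo~\cite{CC} for $d=r=3$, and by Cerf and Manzo~\cite{CM} in general. Holroyd~\cite{Hol} obtained the asymptotics for $d=r=2$, and Balogh, Bollob\'as, Duminil-Copin and Morris~\cite{BBDM} obtained them in all cases.

Much less is known when $d\to\infty$. Balogh and Bollob\'as~\cite{BB} found the order of $p_c([2]^d,2)$. Balogh, Bollob\'as and Morris~\cite{BBM} then determined $p_c([n]^d,2)$ asymptotically for $d\gg\log n$, and proved that, for large $d$,
\begin{equation}\label{old}
\frac{16\lambda}{d^2}\left(1+\frac{\log d}{\sqrt d}\right)2^{-2\sqrt d}\le p_c([2]^d,2)\le\frac{16\lambda}{d^2}\left(1+\frac{5(\log d)^2}{\sqrt d}\right)2^{-2\sqrt d},
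\end{equation}
where $\lambda\approx1.166$ is the least positive zero of $\sum_{k\ge0}(-x)^k/(2^{k^2-k}k!)$. The two-neighbour process on Hamming graphs was studied by Kang, Missethan and Schmid~\cite{KMS}. Precise results are also known on the hypercube when $r=d/2$~\cite{maj}, and, by recent work of Zhu~\cite{Zhu}, when $r$ grows like a power of $d$.

For fixed $r\ge3$, the order of $\log p_c([2]^d,r)$ was conjectured in~\cite[Conjecture~1]{BBM}. Morrison and Noel~\cite{MN} solved the related extremal problem, showing that a smallest percolating set has $(1+o(1))d^{r-1}/r!$ elements, but to our knowledge the conjecture has remained open even for $r=3$. Our main result confirms it.

\begin{thm}\label{hypercube}
For every fixed $r\ge2$,
$$p_c([2]^d,r)=\exp\Big(-\Theta\big(d^{1/2^{r-1}}\big)\Big).$$
\end{thm}

The proof needs no relation between the side length and the dimension. Let
$$\Psi(y):=d\log\left(1+\frac{\sqrt y}{d}\right)\qquad\text{and}\qquad\kappa=\kappa_r(n,d):=\underbrace{\Psi\circ\dots\circ\Psi}_{r-1}\,(d\log n).$$

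\begin{thm}\label{grid}
For every $r\ge2$ there are constants $0<c<C$ such that
$$2^{-C\kappa}\le p_c([n]^d,r)\le2^{-c\kappa}$$
for all $n\ge2$ and all $d\ge r$.
\end{thm}

\begin{rmk}
If $\log n=O(d)$, then $\kappa=\Theta\big((d\log n)^{1/2^{r-1}}\big)$, so Theorem~\ref{hypercube} is the case $n=2$. If $d$ is fixed, then $\kappa$ has the order of the $r$-times iterated logarithm of $n$, in agreement with~\cite{CM}. For $r=2$ and $d=O(\log n)$, a range which~\cite{BBM} leaves open, we obtain $\log(1/p_c)=\Theta\big(d\log(2+d^{-1}\log n)\big)$.
\end{rmk}

The final problem of~\cite{BBM} asks for the correct power of $\log d$ in~\eqref{old}. We show that it is $1$, find the coefficient, and reduce the error to the width of the critical window.

\begin{thm}\label{window}
For every fixed $\alpha\in(0,1)$,
$$p_\alpha([2]^d,2)=\frac{16\lambda}{d^2}\left(1+\frac{2\ln d+O_\alpha(1)}{\sqrt d}\right)2^{-2\sqrt d}.$$
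Moreover, $p_{1-\eps}-p_\eps=\Theta_\eps(p_c/\sqrt d)$ for every sufficiently small fixed $\eps>0$.
\end{thm}

When $r=2$, closed sets are unions of well-separated boxes, and the known proofs rely on this. No such description is available for $r\ge3$. Our substitute is the following deterministic theorem, which is the main step towards Theorems~\ref{hypercube} and~\ref{grid}. Write $\Lambda(S)$ for the smallest box containing a finite non-empty set $S\subset\ZZ^d$, and let
$$\varphi(x):=d\big(2^{x/d}-1\big)\ge x/2.$$

\begin{thm}\label{chain}
For all $a,M\in\N$ there is $c>0$ such that the following holds for every $d$. Let $1/c\le k_1\le\dots\le k_a$, and let $S\subset\ZZ^d$ be a non-empty set with
$$|S|\le\min\big\{k_1^M,\;c\,k_1\cdots k_{a-1}\,\varphi(k_a)\big\}.$$
Then there are sets $\emptyset=H_0\subset H_1\subset\dots\subset H_a\subset\Lambda(S)$, with $S\subset H_a$, such that
\begin{equation}\label{chainprop}
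H_i\text{ is $(i+1)$-closed in $\ZZ^d$}\quad\text{and}\quad|H_i\setminus H_{i-1}|\le2^{k_{a+1-i}}\qquad\text{for each }i\in[a].
\end{equation}
\end{thm}

For example, any set of $ck^3$ points lies in a $3$-closed set which consists of a $2$-closed set of size at most $2^{k^2}$ and at most $2^k$ further points. The large part offers each outside vertex only one neighbour, while the small part is unlikely to be near any other point of $A$ if $p$ is much smaller than $2^{-k}$.

Section~\ref{tools} introduces the rank functions that we use to prove Theorem~\ref{chain} in Section~\ref{chainsec}. The two bounds in Theorem~\ref{grid} are proved in Sections~\ref{uppersec} and~\ref{lowersec}; these proofs are self-contained. Section~\ref{windowsec} deduces Theorem~\ref{window} from the droplet estimates of~\cite{BBM}, and Section~\ref{probsec} lists some open problems.

\section{Tools and notation}\label{tools}

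A \emph{box} is a product $R$ of finite non-empty intervals of integers. If these have $a_1,\dots,a_d$ elements, then we set $\dim(R)=\sum_i(a_i-1)$. Boxes are $2$-closed, and $|R|\le(1+\dim(R)/d)^d$ by the AM--GM inequality. Two boxes $R,R'$ at distance at most two lie in a common box of dimension at most $\dim(R)+\dim(R')+2$. A box is \emph{internally spanned} if the process run inside it, starting from the points of $A$ that it contains, infects all of it.

Note that $(1+m/d)^d\le2^k$ if and only if $m\le\varphi(k)$, and that $\Psi$ is the inverse of the function $x\mapsto\varphi(x)^2$.

\begin{obs}\label{calc}
\begin{enumerate}
\item[$(a)$] If $\varphi(x)\le2d$, then $\varphi(x)\le2x$.
\item[$(b)$] If $0<\eps\le1/2$, then $\varphi(\eps x)^2\le4\eps^2x\varphi(x)$.
\item[$(c)$] We have $\kappa\ge d^{1/2^{r-1}}$, and $\kappa\to\infty$ as $n+d\to\infty$.
\item[$(d)$] Fix $b,B>0$. If $x_r=b\,d\log n$ and $x_{a+1}=\varphi(Bx_a)^2$ for $1\le a<r$, then $x_1=\Theta(\kappa)$. If $b=1$ and $B\le1$, then $x_1\ge\kappa$.
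\end{enumerate}
\end{obs}

\begin{proof}
By convexity $\varphi(x)/x$ is increasing. Since $\varphi(2d)=3d$, this gives $(a)$. It also gives $\varphi(\eps x)\le2\eps\varphi(x/2)$. Writing $u=2^{x/2d}$, we have $d(u-1)\le xu$, so $\varphi(x/2)^2=d^2(u-1)^2\le x\,d(u^2-1)=x\varphi(x)$, and $(b)$ follows. Part $(c)$ holds because $\Psi(y)\ge\min\{\sqrt y,d\}$ and $\Psi(y)\ge\log(1+\sqrt y)$. Finally, $x_a=\Psi(x_{a+1})/B$, and $\Psi$ is increasing and concave with $\Psi(0)=0$. Hence $\Psi(ty)/\Psi(y)$ lies between $1$ and $t$, which gives $(d)$.
\end{proof}

The following spaces of polynomials were introduced, in an equivalent form, by Hambardzumyan, Hatami and Qian~\cite{HHQ}, who used them to simplify the linear algebra of Morrison and Noel~\cite{MN}. Lemma~\ref{rank}$(a)$ below is their basic observation.

Fix a box $\Lambda\subset\ZZ^d$. A \emph{wall} is a hyperplane $\{x:x_i=m+1/2\}$ with $m\in\ZZ$. Each edge crosses one wall, and the edges at a vertex cross different walls. Assign distinct real numbers $c_W$ to the walls $W$. For $j\ge0$, let $\cP_j$ be the space of families $f=(f_v)_{v\in\Lambda}$ of real polynomials in one variable, of degree at most $j$, such that
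$$f_u(c_W)=f_v(c_W)\qquad\text{whenever the edge $uv$ crosses $W$.}$$
For $Z,G\subset\Lambda$, define the \emph{rank of $Z$ over $G$} to be
$$\rho_j(Z\,|\,G):=\dim\big\{f|_Z:f\in\cP_j,\ f|_G=0\big\},$$
and put $\rho_j(Z)=\rho_j(Z\,|\,\emptyset)$. This quantity is increasing in $Z$ and in $j$, is decreasing in $G$, and is at most $(j+1)|Z\setminus G|$. By the rank--nullity theorem it satisfies the \emph{chain rule}
$$\rho_j(Z\cup Z'\,|\,G)=\rho_j(Z\,|\,G)+\rho_j(Z'\,|\,G\cup Z).$$

\begin{lemma}\label{rank}
Let $Z,G\subset\Lambda$ and $j\ge1$.
\begin{enumerate}
\item[$(a)$] If $v\in\Lambda$ has at least $j+1$ neighbours in $G$, then $\rho_j(\{v\}\,|\,G)=0$.
\item[$(b)$] If $C\subset\Lambda$ is a box, then $\rho_j(Z\,|\,G\cup C)\ge\rho_{j-1}(Z\setminus C\,|\,G)$.
\item[$(c)$] $|Z|\le(1+\rho_1(Z)/d)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $(a)$, if $f|_G=0$ then $f_v$ has $j+1$ distinct roots, so $f_v=0$.

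For $(b)$, let $g_v(z)=\sum_W(z-c_W)$, where the sum is over the walls separating $v$ from all of $C$. If $uv$ crosses $W$, then $g_u-g_v$ is a multiple of $z-c_W$, so $g\in\cP_1$. Moreover, $g_v=0$ if and only if $v\in C$. Thus multiplication by $g$ sends each $f\in\cP_{j-1}$ vanishing on $G$ to an element of $\cP_j$ vanishing on $G\cup C$, and it is injective on restrictions to $Z\setminus C$.

For $(c)$, note first that, by $(b)$, adding a point outside $\Lambda(X)$ to a non-empty set $X$ increases $\rho_1(X)$, since $\cP_0$ contains the constants. Let $Z_0=Z\ne\emptyset$. For $i=1,\dots,d$, split $Z_{i-1}$ into $m_i$ non-empty slices according to the $i$th coordinate, and let $Z_i$ be a largest slice. Add the other slices back to $Z_i$ in order of the distance of their $i$th coordinate from that of $Z_i$. Each one increases the rank, so $\rho_1(Z_{i-1})\ge\rho_1(Z_i)+m_i-1$. Hence $\sum_i(m_i-1)\le\rho_1(Z)$. Since $|Z|\le\prod_im_i$, the AM--GM inequality completes the proof.
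\end{proof}

\section{Covering a small set by closed sets}\label{chainsec}

\subsection{An expansion property of the ranks}

On a hypercube of dimension $k$, the rank $\rho_j$ exceeds $\rho_{j-1}$ by a factor of order $k$ (for fixed $j$). We shall show that every set of $2^k$ points, whose rank is not too large, has a subset that behaves in the same way. Fix $j\ge1$, and write $\rho=\rho_{j-1}$ and $\rho^+=\rho_j$.

\begin{prop}\label{expand}
For every $M\in\N$ there is $\gamma=\gamma(M)>0$ such that the following holds for all $k\ge1/\gamma$. Let $Y,G\subset\Lambda$ satisfy $|Y|\ge2^k$, $\rho(Y\,|\,G)\le k^M$, and $\rho(\{v\}\,|\,G)\ge1$ for each $v\in Y$. Then there is a set $Z\subset Y$ with
$$\rho^+(Z\,|\,G)>\gamma k\,\rho(Z\,|\,G).$$
\end{prop}

The proof is by an induction similar in spirit to that of the Kruskal--Katona theorem. It uses the following notion.

\begin{defn}
A set $Z$ is \emph{$\mu$-robust over $G$} if $|Z|-|X|\ge\mu\big(\rho(Z\,|\,G)-\rho(X\,|\,G)\big)$ for every $X\subset Z$.
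\end{defn}

This property is preserved when $\mu$ decreases. We also need three immediate consequences of the definition and the chain rule. The \emph{density} of a non-empty set $X$ is $|X|/\rho(X\,|\,G)$.
\begin{enumerate}
\item[(R1)] If $Z$ is $\mu$-robust over $G$ and $Z'\subset Z$, then $Z\setminus Z'$ is $\mu$-robust over $G\cup Z'$.
\item[(R2)] A subset $X$ of a given set that maximizes $|X|-\mu\rho(X\,|\,G)$ is $\mu$-robust over $G$.
\item[(R3)] If every point of a given set has positive rank over $G$, then a non-empty subset of maximum density $\mu$ is $\mu$-robust over $G$.
\end{enumerate}

\begin{lemma}\label{robust}
Let $K$ be larger than a suitable absolute constant, let $\theta=1/\ln K$, and set
$$F(m,k):=\frac1{24}\big(km^{1-\theta}-m\sqrt K\big).$$
If $k\le K$ and $Z$ is $2^k$-robust over $G$, then $\rho^+(Z\,|\,G)\ge F\big(\rho(Z\,|\,G),k\big)$.
\end{lemma}

\begin{proof}
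We use induction on $|Z|$, for all $G$ and $k$ simultaneously. Let $m=\rho(Z\,|\,G)$. We may assume that $m\ge1$ and $k>\sqrt K$, since otherwise $F(m,k)\le0$. Note that $|Z|\ge2^km$.

If some $v\in Z$ has rank zero over $G$, then $Z\setminus\{v\}$ has rank $m$ over $G\cup\{v\}$, and we are done by (R1) and induction. So assume that there is no such point. Suppose next that a non-empty proper subset $X$ has the maximum density among non-empty subsets of $Z$. This density is at least $2^k$, so the induction hypothesis applies to $X$ over $G$, by (R3), and to $Z\setminus X$ over $G\cup X$, by (R1). The result then follows from the chain rule and the subadditivity of $F(\cdot,k)$. We may therefore assume that, with $\mu=|Z|/m\ge2^k$,
\begin{equation}\label{dense}
|X|\le\mu\,\rho(X\,|\,G)\qquad\text{for every }X\subset Z.
\end{equation}

There is a box $C\subset\Lambda$ with $|Z|/4<|Z\cap C|\le|Z|/2$. Indeed, start with $C=\Lambda$, and while $C$ contains more than half of $Z$, cut it along a wall separating two points of $Z\cap C$ and keep a part containing at least half of $Z\cap C$. Let $Z'$ maximize $|X|-\mu\rho(X\,|\,G)/8$ over $X\subset Z\cap C$. By (R2), $Z'$ is $2^{k-3}$-robust over $G$. Also $|Z'|\ge|Z\cap C|-\mu m/8>\mu m/8$, so $a:=\rho(Z'\,|\,G)>m/8$ by~\eqref{dense}. Let $b=m-a$.

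We bound the rank of the remainder in two ways. By (R1) and induction, $\rho^+(Z\,|\,G\cup Z')\ge F(b,k)$. By Lemma~\ref{rank}$(b)$ and~\eqref{dense},
$$\rho^+(Z\,|\,G\cup Z')\ge\rho^+(Z\,|\,G\cup C)\ge\rho(Z\setminus C\,|\,G)\ge|Z\setminus C|/\mu\ge m/2.$$
Applying the induction hypothesis to $Z'$ as well, we obtain
$$\rho^+(Z\,|\,G)\ge F(a,k-3)+\max\big\{m/2,\,F(b,k)\big\}.$$
It remains to compare this with $F(m,k)$. Set $\beta=b/m<7/8$.

\medskip\noindent
Case 1: $\beta\le9/k$. Since $a\ge1$ we have $m^{1-\theta}-a^{1-\theta}\le b$, and so
$$F(m,k)-F(a,k-3)\le(kb+3m)/24\le m/2.$$

\noindent
Case 2: $\beta>9/k$. Using $(1-\beta)^{1-\theta}\ge1-\beta$ and $\beta^{-\theta}\ge1+\theta\ln(1/\beta)$, we get
\begin{align*}
24\big(F(a,k-3)+F(b,k)-F(m,k)\big)&=k\big(a^{1-\theta}+b^{1-\theta}-m^{1-\theta}\big)-3a^{1-\theta}\\
&\ge m^{1-\theta}\big(k\theta\beta\ln(1/\beta)-3\big).
\end{align*}
The function $k\theta\beta\ln(1/\beta)$ is concave in $\beta$. It equals $9\ln(k/9)/\ln K$ at $\beta=9/k$, and is at least $k/(10\ln K)$ at $\beta=7/8$. Both values exceed $3$, as $k>\sqrt K$ and $K$ is large. This completes the induction.
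\end{proof}

\begin{proof}[Proof of Proposition~\ref{expand}]
We may assume that $k$ is large in terms of $M$. Let $K=k/2$, and let $Z$ be a non-empty subset of $Y$ of maximum density. Its density is at least $2^k/k^M\ge2^K$, so $Z$ is $2^K$-robust over $G$. Its rank $m$ satisfies $1\le m\le K^{2M}$, and so $m^{-\theta}\ge e^{-2M}$. By Lemma~\ref{robust},
$$\rho^+(Z\,|\,G)\ge\frac m{24}\big(e^{-2M}K-\sqrt K\big)>\frac{e^{-2M}}{100}\,km.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{chain}}

Let $\gamma=\gamma(M+1)<1$ be given by Proposition~\ref{expand}, and let $c=\gamma^a/(a+1)$. We work in $\Lambda=\Lambda(S)$. Define weights by $w_a=1$ and $w_{i-1}=\gamma k_{a+1-i}\,w_i$ for $2\le i\le a$. Thus $w_i\ge1$ for each $i$, and $w_1=\gamma^{a-1}k_1\cdots k_{a-1}$. Among all chains $\emptyset=H_0\subset H_1\subset\dots\subset H_a\subset\Lambda$ with $S\subset H_a$, choose one that minimizes the \emph{cost}
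$$\sum_{i=1}^aw_i\,\rho_i(H_i\,|\,H_{i-1}),$$
and, subject to this, maximizes $\sum_i|H_i|$. By comparison with the chain in which $H_{a-1}=\emptyset$ and $H_a=S$, the cost is at most $(a+1)|S|$.

We first claim that
\begin{equation}\label{flat}
\rho_i(\{v\}\,|\,H_i)\ge1\qquad\text{for each $i\in[a]$ and $v\in\Lambda\setminus H_i$.}
\end{equation}
If not, then add $v$ to each of $H_i,\dots,H_a$. The first $i$ terms of the cost do not change. For $j>i$ the rank in the $j$th term becomes $\rho_j(H_j\,|\,H_{j-1}\cup\{v\})$, which is no larger than before. This contradicts the choice of the chain. By~\eqref{flat} and Lemma~\ref{rank}$(a)$, and since $\Lambda$ is $2$-closed, each $H_i$ is $(i+1)$-closed in $\ZZ^d$.

Next, $\rho_1(H_1)\le(a+1)|S|/w_1\le\varphi(k_a)$, and so $|H_1|\le2^{k_a}$ by Lemma~\ref{rank}$(c)$.

Finally, let $2\le i\le a$, and put $k=k_{a+1-i}$, $G=H_{i-1}$ and $Y=H_i\setminus G$. We have
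$$\rho_{i-1}(Y\,|\,G)\le\rho_i(Y\,|\,G)\le(a+1)|S|\le k^{M+1}.$$
Suppose that $|Y|>2^k$. By~\eqref{flat} and Proposition~\ref{expand}, there is a set $Z\subset Y$ with $\rho_i(Z\,|\,G)>\gamma k\rho_{i-1}(Z\,|\,G)$. Replace $H_{i-1}$ by $G\cup Z$. By the chain rule, the cost changes by
$$w_{i-1}\,\rho_{i-1}(Z\,|\,G)-w_i\,\rho_i(Z\,|\,G)<0,$$
a contradiction. Hence~\eqref{chainprop} holds. \qed

\section{An upper bound for the critical probability}\label{uppersec}

In this section and the next, $r$ is fixed, $d\ge r$, and $n+d$ is sufficiently large. This suffices for Theorem~\ref{grid}, since $0<p_c<1$ in each of the finitely many remaining cases.

The upper bound is the easier direction. We use the standard method of growing a box one face at a time (see Schonmann~\cite{Sch}), and need only make the estimates uniform in $d$. Define $K_1,\dots,K_r$ by
$$K_r=\tfrac14d\log n\qquad\text{and}\qquad K_{j+1}=\varphi(16rK_j)^2,$$
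and let $p=2^{-K_1}$. By Observation~\ref{calc}, $K_1=\Theta(\kappa)$ is large, and so $K_{j+1}\ge10K_j$.

For $j\in[r]$, a \emph{$j$-box} is a product of $d-r+j$ intervals whose sizes differ by at most one. Let $P_j(R)$ denote the probability that $R$ is internally spanned in the $j$-neighbour process, and set $\delta_j=20^{1-j}/2$.

\begin{lemma}\label{grow}
Let $j\in[r]$, and let $R$ be a $j$-box. Then
\begin{enumerate}
\item[$(a)$] $P_j(R)\ge2^{-K_j}$;
\item[$(b)$] if $|R|\ge2^{4K_j}$, then $P_j(R)\ge1-\exp(-|R|^{\delta_j})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. Both parts hold for $j=1$, since $P_1(R)=1-(1-p)^{|R|}$. Let $j\ge2$ and $m=d-r+j$, and note that $\max\{2,d/r\}\le m\le d$.

If $R'\subsetneq R$ is a $j$-box, then some shortest side of $R'$ is shorter than the corresponding side of $R$. Extending this side by one inside $R$ gives a new $j$-box $R'\cup F$. The \emph{face} $F$ is a $(j-1)$-box with $|R'|^{1/2}\le|F|\le|R'|$. If $R'$ is infected, and $F$ is internally spanned in the $(j-1)$-neighbour process, then $F$ becomes infected.

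Starting from a single vertex $R_0$, we obtain in this way $j$-boxes $R_{t+1}=R_t\cup F_t$ ending with $R$. The shortest side of $R_t$ has size $1+\lfloor t/m\rfloor$. Since $\log(1+x)\ge x$ on $[0,1]$,
$$\log|R_t|\ge\sum_{u=0}^{t-1}\frac1{1+u/m}\ge m\ln\Big(1+\frac tm\Big)\ge\frac d{2r}\log\Big(1+\frac td\Big).$$
Hence $|F_t|\ge2^{4K_{j-1}}$ for all $t\ge T:=\varphi(16rK_{j-1})$. Also $|F_t|\ge\sqrt t$. The faces are disjoint and $T\ge8rK_{j-1}$ is large, so by induction
$$P_j(R)\ge p\cdot2^{-(T+1)K_{j-1}}\Big(1-\sum_{t\ge T}\exp\big(-t^{\delta_{j-1}/2}\big)\Big)\ge2^{-4TK_{j-1}}\ge2^{-T^2}=2^{-K_j}.$$

For $(b)$, choose $R'=R_t$ with $|R|^{1/4}/2<|R'|\le|R|^{1/4}$. Since $\lfloor x/y\rfloor\ge x/y^2$ for integers $1\le y\le x$, the box $R$ contains at least $|R|/|R'|^2\ge|R|^{1/2}$ disjoint translates of $R'$. By $(a)$, the probability that none of them is internally spanned is at most $\exp(-|R|^{1/4})$. For each translate, fix a sequence of faces growing it to $R$. Altogether there are at most $|R|^2$ such faces, and each has size at least $|R|^{1/10}\ge2^{4K_{j-1}}$. Therefore
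$$1-P_j(R)\le\exp\big(-|R|^{1/4}\big)+|R|^2\exp\big(-|R|^{\delta_{j-1}/10}\big)\le\exp\big(-|R|^{\delta_j}\big).\qedhere$$
\end{proof}

The grid $[n]^d$ is an $r$-box of size $2^{4K_r}$. By Lemma~\ref{grow}$(b)$ we have $p_c([n]^d,r)\le2^{-K_1}$, which is the upper bound in Theorem~\ref{grid}.

\section{A lower bound on the critical probability}\label{lowersec}

We shall merge the points of $A$ into clusters, as in the rectangles and cubes processes of~\cite{Hol,BB}, but with the sets given by Theorem~\ref{chain} in place of boxes. The new feature is that a cluster need not absorb every nearby cluster, since small clusters are harmless near its inner layers.

Let $M=2^{r+1}$. Choose a constant $0<\eps\le1/4$ such that $4\eps^2$ is at most the constant $c$ of Theorem~\ref{chain} for each $a<r$. Define $k_1,\dots,k_r$ and $s_1,\dots,s_r$ by
$$k_r=d\log n,\qquad k_{a+1}=\varphi(\eps k_a)^2,\qquad s_a=k_a/k_1.$$
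By Observation~\ref{calc}, $k_1=\Theta(\kappa)$ is large and $d\le k_1^{2^{r-1}}$. In particular $1=s_1<s_2<\dots<s_r$. Say that a set $S$ has \emph{stage} $a<r$ if $s_a\le|S|<s_{a+1}$, and stage $r$ if $|S|\ge s_r$.

\begin{lemma}\label{cover}
If $S\subset\ZZ^d$ has stage $a<r$ and $\dim\Lambda(S)\le2|S|$, then there is a chain $\emptyset=H_0\subset\dots\subset H_a\subset\Lambda(S)$ with $S\subset H_a$ that satisfies~\eqref{chainprop}.
\end{lemma}

\begin{proof}
Let $u=2^{k_a/2d}$, and note that $k_{a+1}\le d^2u$. If $u\ge d+1$, then
$$\dim\Lambda(S)\le2s_{a+1}\le k_{a+1}\le d(u-1)(u+1)=\varphi(k_a).$$
Hence $|\Lambda(S)|\le2^{k_a}$, and we may take $H_1=\dots=H_a=\Lambda(S)$.

If $u<d+1$, then $|S|\le k_{a+1}\le2d^3\le k_1^M$, and $k_a\le2d\log(d+1)\le4d^2$. For each $b<a$ we thus have $\varphi(\eps k_b)=k_{b+1}^{1/2}\le2d$, and so $k_{b+1}\le4\eps^2k_b^2$ by Observation~\ref{calc}$(a)$. Also $k_{a+1}\le4\eps^2k_a\varphi(k_a)$ by Observation~\ref{calc}$(b)$. Therefore
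$$|S|<s_{a+1}=\prod_{b=1}^a\frac{k_{b+1}}{k_b}\le4\eps^2k_1\cdots k_{a-1}\,\varphi(k_a),$$
and Theorem~\ref{chain} applies.
\end{proof}

For each set $S$ as in Lemma~\ref{cover}, fix such a chain $H_i(S)$, and write $H(S)=H_a(S)$. We make these choices so that they commute with translations of $\ZZ^d$, by choosing once in each translation class. They do not depend on $A$.

\begin{defn}
Every one-point set is a \emph{cluster}. Let $S$ and $T$ be disjoint clusters with $|S|\ge|T|$, of stages $a<r$ and $b$ respectively. They \emph{clash} if
$$\dist\big(H_i(S)\setminus H_{i-1}(S),\,H(T)\big)\le2\qquad\text{for some }i\text{ with }a+1-b\le i\le a,$$
and in that case $S\cup T$ is a cluster.
\end{defn}

If $S$ and $T$ clash, then $\Lambda(S)$ and $\Lambda(T)$ are at distance at most two. By induction every cluster satisfies $\dim\Lambda(S)\le2|S|-2$, so the chains needed in the definition exist.

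\begin{lemma}\label{closed}
If $A\subset[n]^d$ percolates, then either $A$ contains a cluster of stage $r$, or every vertex of $[n]^d$ lies in $H(S)$ for some cluster $S\subset A$ of stage less than $r$.
\end{lemma}

\begin{proof}
Suppose that $A$ contains no cluster of stage $r$. Start with the partition of $A$ into single points, and merge clashing pairs for as long as possible. We obtain a partition $\mathcal C$ of $A$ into clusters, no two of which clash. It suffices to show that $U=\bigcup_{S\in\mathcal C}H(S)$ is $r$-closed, since it contains $A$.

Fix $v\notin U$, and let $\mathcal C_v$ be the family of those $S\in\mathcal C$ for which $H(S)$ contains a neighbour of $v$. We prove by induction on $a$ that if all members of a family $\mathcal T\subset\mathcal C_v$ have stage at most $a$, then $\bigcup_{T\in\mathcal T}H(T)$ contains at most $a$ neighbours of $v$. The case $a=r-1$ is what we need.

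The statement is trivial if $\mathcal T$ is empty, as it must be when $a=0$. Otherwise let $S$ be a largest member of $\mathcal T$; we may assume that its stage is exactly $a$. Let $i$ be maximal such that $H_i(S)\setminus H_{i-1}(S)$ contains a neighbour of $v$. All the neighbours of $v$ in $H(S)$ lie in the $(i+1)$-closed set $H_i(S)$, so there are at most $i$ of them. For any other $T\in\mathcal T$, the set $H(T)$ is within distance two of $H_i(S)\setminus H_{i-1}(S)$. Since $S$ and $T$ do not clash, $T$ has stage at most $a-i$. By induction, these sets $H(T)$ together contain at most $a-i$ neighbours of $v$, and the claim follows.
\end{proof}

Let $N(s)$ be the number of translation classes of clusters of size $s$.

\begin{lemma}\label{count}
$N(s)\le2^{3rk_1s}$ for every $s\in\N$.
\end{lemma}

\begin{proof}
Fix a cluster $S$ of stage $a<r$, and a cluster $T$ of stage $b$ with $|T|\le|S|$. By~\eqref{chainprop}, the layers $H_i(S)\setminus H_{i-1}(S)$ with $i\ge a+1-b$ have at most $r2^{k_b}$ points in total, and $|H(T)|\le r2^{k_b}$. Hence the number of translates of $T$ that clash with $S$ is at most
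$$r2^{k_b}\cdot(2d+1)^2\cdot r2^{k_b}\le2^{3k_b}.$$

The formation of a cluster of size $s$ is described by a plane binary tree with $s$ leaves, and there are at most $4^s$ such trees. Given the tree, the translation class of the cluster is determined by the relative position of the two parts at each internal node. A binary tree with $s$ leaves has at most $s/s_b$ nodes both of whose children have at least $s_b$ leaves below them. (By induction there are at most $s/s_b-1$ when $s\ge s_b$.) So at most $s/s_b$ nodes have a smaller part of stage $b$. Since $k_b/s_b=k_1$,
$$N(s)\le4^s\prod_{b=1}^{r-1}2^{3k_bs/s_b}=4^s\,2^{3(r-1)k_1s}\le2^{3rk_1s}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems~\ref{hypercube} and~\ref{grid}]
Let $p=2^{-5rk_1}$, so that $N(s)p^s\le2^{-2rk_1s}$. A cluster has at most $n^d=2^{k_r}$ translates inside $[n]^d$. If $S$ has size $s$ and stage $a<r$, then $|H(S)|\le r2^{k_a}\le r2^{k_1s}$, and this bounds the number of translates of $S$ for which $H(S)$ contains a given vertex. By Lemma~\ref{closed} and the union bound,
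$$\Pr_p(A\text{ percolates})\le2^{k_r}\sum_{s\ge s_r}2^{-2rk_1s}+r\sum_{s\ge1}2^{k_1s-2rk_1s}.$$
Since $k_1s_r=k_r$, the right-hand side tends to zero as $n+d\to\infty$. Thus $p_c([n]^d,r)\ge2^{-5rk_1}$, where $k_1=\Theta(\kappa)$. Together with Section~\ref{uppersec} this proves Theorem~\ref{grid}, and Theorem~\ref{hypercube} is the case $n=2$.
\end{proof}

\section{The critical window for the two-neighbour process}\label{windowsec}

From now on $G=[2]^d$ and $r=2$. We begin by stating the results that we need from~\cite{BB,BBM}.

A sequence $(a_0,\dots,a_\ell)$ is a \emph{spanning sequence} if $a_{j+1}$ is at distance exactly two from $[\{a_0,\dots,a_j\}]$ for each $j<\ell$; it then spans a subcube of dimension $2\ell$. The cube $[2]^{2\ell}$ has $4^\ell\prod_{j=0}^{\ell-1}\binom{2\ell-2j}2 4^j=(2\ell)!\,2^{\ell^2}$ spanning sequences of this length. Let $\cS(\ell)$ be the family of their underlying sets, and let $P(k,p)$ be the probability that $[2]^k$ is internally spanned.

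\begin{thm}[Balogh, Bollob\'as and Morris~\cite{BBM}]\label{droplet}
For every $\ell\ge0$,
$$\tfrac25(2\ell)!\,\lambda^{-\ell}2^{\ell^2}\le|\cS(\ell)|\le(2\ell)!\,\lambda^{-\ell}2^{\ell^2}.$$
Moreover, there is $\delta>0$ such that if $\ell^24^\ell p\le\delta$, then
$$P(2\ell,p)\le(2\ell)!\,\lambda^{-\ell}2^{\ell^2}p^{\ell+1}\quad\text{and}\quad P(2\ell+1,p)\le5(2\ell+1)!\,\lambda^{-\ell}2^{(\ell+1)^2}p^{\ell+2}.$$
\end{thm}

We also use two standard consequences of the cubes process (see~\cite{BB} or~\cite{BBM}).
\begin{enumerate}
\item[(C1)] If $A$ percolates and $1\le k\le d$, then there are subcubes $S,T$ at distance at most two, internally spanned by disjoint subsets of $A$, with $\dim T\le\dim S<k\le\dim S+\dim T+2$.
\item[(C2)] For every non-empty $Y$, the set $[Y]$ is a disjoint union of internally spanned subcubes, and a subcube spanned by $s$ points has dimension at most $2s-2$. In particular, $|[Y]|\le4^{|Y|-1}$.
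\end{enumerate}

Fix $t\in\RR$, and let
$$p=p(t):=\frac{16\lambda}{d^2}\left(1+\frac{2\ln d+t}{\sqrt d}\right)2^{-2\sqrt d},\qquad q:=\frac{d^2p}\lambda,\qquad E_\ell:=2^dp\,(q/4)^\ell\,2^{\ell^2}.$$
If $\ell=\sqrt d+x$ with $x=O(1)$, then $(q/4)^\ell=4^{\ell-\ell\sqrt d}\,d^2e^{t+o(1)}$, and hence
\begin{equation}\label{Eell}
E_\ell=\big(16\lambda+o(1)\big)\,e^t\,2^{x^2+2x}\qquad\text{and}\qquad d^24^\ell p=\big(16\lambda+o(1)\big)4^x
\end{equation}
as $d\to\infty$. In what follows $d$ is large in terms of $t$, and no constant depends on $t$.

\subsection{The first moment}

The next lemma is implicit in the proof of the lower bound in~\eqref{old}. We include the short calculation.

\begin{lemma}\label{first}
$\Pr_p(A\text{ percolates})=O(e^t)$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\sqrt d\,\rceil-2$ and $h=2\ell-2$, so that $q2^h\le2$ by~\eqref{Eell}. For $k<2\ell$ we have $2^kp\le1$, and Theorem~\ref{droplet} gives $\binom dkP(k,p)=O\big(p\,q^{k/2}2^{k^2/4}\big)$. There are at most $2^dd^2\binom dk\binom dm$ pairs of subcubes of dimensions $k$ and $m$ at distance at most two. By (C1) and the van den Berg--Kesten inequality~\cite{vBK}, the probability of percolation is at most a constant times
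$$2^dd^2p^2\sum_{k,m}g(k,m),\qquad\text{where }g(k,m)=q^{(k+m)/2}\,2^{(k^2+m^2)/4},$$
and the sum is over $0\le m\le k\le h+1$ with $k+m\ge h$. Write $u=k+m-h$, so that $0\le u\le m+1$. Since $k\ge\max\{m,h/2\}$,
$$\frac{g(k,m)}{g(h,0)}=(q2^h)^{u/2}\,2^{u^2/4-km/2}\le2^{m+1-km/4}\le2^{m+1-hm/8}.$$
There are at most $m+2$ values of $k$ for each $m$, so the sum is $O(g(h,0))$. Finally, $2^dd^2p^2g(h,0)=2\lambda E_\ell=O(e^t)$.
\end{proof}

\subsection{The second moment}

The variance bound in~\cite{BBM} exceeds the mean by a factor of $d^{3\log d}$, and this causes the gap in~\eqref{old}. We remove that factor by counting only those spanning sets from which it is hard to split off a few points. For $S\in\cS(\ell)$, let $D_m(S)$ be the number of facets (subcubes of codimension one) of $[2]^{2\ell}$ that contain at most $m$ points of $S$.

\begin{lemma}\label{good}
There is an absolute constant $C_0$ such that, for every $\ell\ge1$, at least half of the sets $S\in\cS(\ell)$ satisfy $D_m(S)\le C_0(7/4)^m$ for all $m\ge1$.
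\end{lemma}

\begin{proof}
We count pairs $(S,F)$, where $F$ is a facet with $|S\cap F|\le m$. Order $S$ as a spanning sequence, and let $j\ge1$ be least such that the coordinate defining $F$ is not constant on $\{a_0,\dots,a_j\}$. Fix $j$. By Theorem~\ref{droplet}, the number of choices for the set $\{a_0,\dots,a_{j-1}\}$ is at most $\lambda^{1-j}$ times the number of choices for the sequence $(a_0,\dots,a_{j-1})$. Once $a_j$ is also chosen, there are at most four choices for $F$. For each later point, exactly half of the available choices lie in $F$, whatever the earlier choices were. So the number of pairs is at most
$$\sum_{j=1}^\ell4\lambda^{1-j}(2\ell)!\,2^{\ell^2}\,\Pr\big(\Bin(\ell-j,1/2)\le m\big)\le10\lambda\,|\cS(\ell)|\sum_{i\ge0}\lambda^i\Big(\frac32\Big)^m\Big(\frac56\Big)^i.$$
Here we applied Markov's inequality to $(2/3)^B$, where $B\sim\Bin(i,1/2)$. As $\lambda<6/5$, the average of $D_m$ over $\cS(\ell)$ is $O((3/2)^m)$. The lemma follows from Markov's inequality and a union bound over $m$.
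\end{proof}

Call the sets in Lemma~\ref{good}, and their copies in subcubes of $[2]^d$, \emph{good}. Fix $y\in\N$, and from now on let $\ell=\lceil\sqrt d\,\rceil+y$ and $\sigma=d^24^\ell p$. By~\eqref{Eell}, $16\cdot4^y\le\sigma\le80\cdot4^y$. Let $X$ be the number of subcubes $Q$ of dimension $2\ell$ for which $A\cap Q$ is a good set spanning $Q$, and let $\mu$ be the expected number of good $(\ell+1)$-sets contained in $A$. Since $4^\ell p\to0$, we have $\Ex X=(1+o(1))\mu$. Since $(2\ell)!\binom d{2\ell}=(e^{-2}+o(1))d^{2\ell}$, Theorem~\ref{droplet} and Lemma~\ref{good} give
\begin{equation}\label{mean}
\mu\ge\tfrac12\,2^{d-2\ell}\binom d{2\ell}|\cS(\ell)|\,p^{\ell+1}=\Omega(E_\ell)=\Omega(e^t).
\end{equation}

\begin{lemma}\label{second}
$\Ex X^2\le\mu^2+C_y\mu$, where $C_y$ depends only on $y$.
\end{lemma}

\begin{proof}
Consider two cubes $Q,Q'$ counted by $X$, and let $S=A\cap Q$ and $S'=A\cap Q'$. Pairs with $S\cap S'=\emptyset$ contribute at most $\mu^2$, and pairs with $S=S'$ at most $\mu$. In the remaining case $B:=S\cap S'=S\cap Q'$ has $\ell+1-m$ points for some $m\in[\ell]$. Fix $S$ and $m$.

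Each point of $S\setminus B$ lies outside $Q'$. As $Q$ meets $Q'$, the point lies in a facet of $Q$ disjoint from $Q'$, and this facet contains at most $m$ points of $S$. Since $S$ is good, there are at most $(mD_m(S))^m\le(C_0m)^m(7/4)^{m^2}$ choices for $B$.

Now fix $B$, and list $S'\setminus B$ as $c_1,\dots,c_m$ in the order of a spanning sequence $(a_0,\dots,a_\ell)$ of $S'$. Unless $c_i=a_0$, the point $c_i$ is within distance two of $[B\cup\{c_1,\dots,c_{i-1}\}]$. By (C2), there are then at most $d^24^{\ell-m+i-1}$ choices for it. If $c_1=a_0$, then $c_1$ is within distance $2m$ of the first element of $B$ in the sequence, and so there are at most $d^2(d+1)^{2m}$ choices for $c_1$. Hence the expected number of such sets $S'\setminus B$ contained in $A$ is at most
$$\big(1+(d+1)^{2m}4^{m-\ell}\big)\prod_{i=1}^m\big(d^24^{\ell-m+i-1}p\big)\le\big(1+(d+1)^{2m}4^{m-\ell}\big)\,\sigma^m2^{-m^2}.$$
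The remaining pairs therefore contribute at most
$$\mu\sum_{m=1}^\ell(C_0m\sigma)^m\Big(\frac78\Big)^{m^2}\big(1+(d+1)^{2m}4^{m-\ell}\big)\le\mu\Big(O_y(1)+4^{-\ell}e^{O((\log d)^2)}\Big).$$
This is $O_y(\mu)$, because $\ell\ge\sqrt d$.
\end{proof}

\subsection{Proof of Theorem~\ref{window}}

We first show that a cube of dimension $2\ell$ is likely to grow.

\begin{lemma}\label{finish}
If $Q$ is a subcube of dimension $2\ell$, then $Q\cup A$ percolates with probability at least $1-2\exp(-4^y)-o(1)$.
\end{lemma}

\begin{proof}
Let $Q_0=Q$. Given an infected cube $Q_j$ of dimension $2\ell+2j\le d/2$, examine the vertices at distance two from $Q_j$ whose nearest point in $Q_j$ is not in $Q_{j-1}$ (with no restriction if $j=0$). For $j\ge1$ these are at distance at least three from $Q_{j-1}$, so they have not been examined before. There are at least $d^24^{\ell+j}/16$ of them. If one of them, $v$, belongs to $A$, then let $Q_{j+1}=[Q_j\cup\{v\}]$. The probability that some step fails is at most $\sum_{j\ge0}\exp(-4^j\sigma/16)\le2\exp(-4^y)$.

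If no step fails, then we infect a subcube of dimension greater than $d/2$. With probability at least $1-3^d\exp(-2^{d/2}p)=1-o(1)$, every subcube of dimension at least $d/2$ meets $A$. In that case the infected cube fills an adjacent parallel copy of itself, and continues to do so until it is the whole of $[2]^d$.
\end{proof}

Let $X'$ be the number of cubes $Q$ counted by $X$ for which $Q\cup A$ percolates. If $X'>0$, then $A$ percolates. The event in Lemma~\ref{finish} depends only on $A\setminus Q$, so $\Ex X'\ge(1-2\exp(-4^y)-o(1))\mu$. By the Cauchy--Schwarz inequality, Lemma~\ref{second} and~\eqref{mean},
\begin{equation}\label{final}
\Pr_{p(t)}(A\text{ percolates})\ge\frac{(\Ex X')^2}{\Ex X^2}\ge\frac{\big(1-2\exp(-4^y)\big)^2}{1+C'_ye^{-t}}-o(1),
\end{equation}
where $C'_y$ depends only on $y$.

Given $\alpha\in(0,1)$, Lemma~\ref{first} provides a constant $t_-$ such that $p_\alpha\ge p(t_-)$ for all large $d$. Choosing first $y$ and then $t_+$ large in~\eqref{final}, we also obtain $p_\alpha\le p(t_+)$. This proves the formula for $p_\alpha$, and the bound $p_{1-\eps}-p_\eps=O_\eps(p_c/\sqrt d)$.

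Finally, let $t_0$ be a constant with $p_{1/2}\ge p(t_0)$ for all large $d$. By~\eqref{final} with $y=1$, the probability of percolation at $p(t_0-1)$ is bounded away from zero. Hence, for every sufficiently small $\eps>0$,
$$p_{1-\eps}-p_\eps\ge p(t_0)-p(t_0-1)=\Omega\big(p_c/\sqrt d\big).$$
This completes the proof of Theorem~\ref{window}. \qed

\section{Open problems}\label{probsec}

For $r\ge3$, our upper and lower bounds on $\log(1/p_c)$ differ by a large constant factor, and we do not know whether this constant can be identified.

\begin{prob}
For fixed $r\ge3$, does $d^{-1/2^{r-1}}\log\big(1/p_c([2]^d,r)\big)$ converge as $d\to\infty$? If so, what is the limit?
\end{prob}

The constants in Theorem~\ref{grid} depend on $r$, so it says nothing about thresholds that grow with the dimension.

\begin{prob}
Determine the order of $\log p_c([2]^d,r)$ when $r\to\infty$ and $r=d^{o(1)}$.
\end{prob}

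For $r=2$, the problem posed in~\cite{BBM} of finding $p_c([n]^d,2)$ for $1\ll d=O(\log n)$ is solved here only on the logarithmic scale. On the hypercube, Theorem~\ref{window} locates the critical window, but it does not describe the transition inside it. The estimates of Section~\ref{windowsec} suggest the following answer, which we have not proved.

\begin{prob}
Is there a positive function $\Xi$ of period one such that, for each fixed $t\in\RR$,
$$\Pr_{p(t)}\big(A\text{ percolates in }[2]^d\big)=1-\exp\big(-\Xi(\sqrt d)\,e^t\big)+o(1)\,?$$
\end{prob}

\begin{thebibliography}{99}

\bibitem{AL} M. Aizenman and J.L. Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} \textbf{21} (1988), 3801--3813.

\bibitem{BB} J. Balogh and B. Bollob\'as, Bootstrap percolation on the hypercube, \emph{Probab. Theory Related Fields} \textbf{134} (2006), 624--648.

\bibitem{BBDM} J. Balogh, B. Bollob\'as, H. Duminil-Copin and R. Morris, The sharp threshold for bootstrap percolation in all dimensions, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012), 2667--2701.

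\bibitem{maj} J. Balogh, B. Bollob\'as and R. Morris, Majority bootstrap percolation on the hypercube, \emph{Combin. Probab. Comput.} \textbf{18} (2009), 17--51.

\bibitem{BBM} J. Balogh, B. Bollob\'as and R. Morris, Bootstrap percolation in high dimensions, \emph{Combin. Probab. Comput.} \textbf{19} (2010), 643--692; arXiv:0907.3097. Theorem~\ref{droplet} above is taken from Theorems~3 and~7 of the arXiv version.

\bibitem{vBK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} \textbf{22} (1985), 556--569.

\bibitem{CC} R. Cerf and E.N.M. Cirillo, Finite size scaling in three-dimensional bootstrap percolation, \emph{Ann. Probab.} \textbf{27} (1999), 1837--1850.

\bibitem{CM} R. Cerf and F. Manzo, The threshold regime of finite volume bootstrap percolation, \emph{Stochastic Process. Appl.} \textbf{101} (2002), 69--82.

\bibitem{CLR} J. Chalupa, P.L. Leath and G.R. Reich, Bootstrap percolation on a Bethe lattice, \emph{J. Phys. C} \textbf{12} (1979), L31--L35.

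\bibitem{HHQ} L. Hambardzumyan, H. Hatami and Y. Qian, Lower bounds for graph bootstrap percolation via properties of polynomials, \emph{J. Combin. Theory Ser. A} \textbf{174} (2020), 105253; arXiv:1708.04640.

\bibitem{Hol} A.E. Holroyd, Sharp metastability threshold for two-dimensional bootstrap percolation, \emph{Probab. Theory Related Fields} \textbf{125} (2003), 195--224.

\bibitem{KMS} M. Kang, M. Missethan and D. Schmid, Bootstrap percolation on the high-dimensional Hamming graph, arXiv:2406.13341.

\bibitem{MN} N. Morrison and J.A. Noel, Extremal bounds for bootstrap percolation in the hypercube, \emph{J. Combin. Theory Ser. A} \textbf{156} (2018), 61--84; arXiv:1506.04686.

\bibitem{Sch} R.H. Schonmann, On the behavior of some cellular automata related to bootstrap percolation, \emph{Ann. Probab.} \textbf{20} (1992), 174--193.

\bibitem{Zhu} F. Zhu, Bootstrap percolation on the hypercube, arXiv:2610.26615.

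\end{thebibliography}

\end{document}
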